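# Blow-up, non-uniqueness and singular sets for doubly nonlinear parabolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the system $\partial_tD\psi(v)=\operatorname{div}DF(Dv)$ with $\psi$ and $F$ smooth and uniformly convex. In every space dimension $n\ge3$ we show that a solution with smooth initial and boundary data can become discontinuous and then continue in two different ways. The discontinuity can form even when the diffusion is the Laplacian. Neither phenomenon occurs for $n\le2$. In all dimensions, the singular set of every weak solution has parabolic dimension at most $n-\delta$.

## 1. Introduction

We consider $\mathbb R^m$-valued solutions, in $n$ space dimensions, of
$$\partial_tD\psi(v)=\operatorname{div}DF(Dv).\tag{1.1}$$
Throughout, $\psi$ and $F$ are *admissible*: they are $C^2$, with Hessians between $\lambda I$ and $\Lambda I$ for some $0<\lambda\le\Lambda$. They are *smooth admissible* if they are also $C^\infty$, with bounded derivatives of every order $\ge2$.

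A *weak solution* is a distributional solution that is locally in $L^2_tH^1_x$. This is the class of Alt and Luckhaus [AL]. It is *strong* if also $v\in L^\infty_tH^1_x$ and $v_t\in L^2$ locally. Strong solutions are the ones studied by Hynd [H1], who calls them weak. The *singular set* $\Sigma(v)$ is the complement of the largest open set on which $v$ and $Dv$ are locally Hölder continuous.

In the Cauchy–Dirichlet problem, $\Omega$ is a smooth bounded domain and the boundary datum $v^D$ belongs to $C^\infty(\overline\Omega\times[t_0,t_1])$. We require
$$v\in C([t_0,t_1];L^2),\qquad v-v^D\in L^2H^1_0,\qquad v(t_0)=v_0.$$
Here "strong" means that the additional bounds hold globally.

### Previous results

*Uniqueness.* Existence is due to Alt and Luckhaus [AL]. Uniqueness is known if $\psi$ is quadratic (by monotonicity), if $F$ is quadratic [AL], and for scalar equations (Otto [O]). See [ALP, AP] for recent scalar results with time-dependent boundary data. The known counterexamples involve multivalued operators [DS] or nonconvex $F$ [MRS, GKY]. To my knowledge, uniqueness for (1.1) with both nonlinearities present has been open.

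*Partial regularity.* Hynd [H1] proved that for strong solutions $\Sigma(v)$ has parabolic Hausdorff dimension at most $n+2-2\beta$, for a small $\beta>0$. Much more is known when $\psi$ is quadratic. The dimension is then at most $n-\delta$ (Duzaar and Mingione [DM]). Moreover, $\Sigma(v)=\emptyset$ for $n\le2$, and $v$ is Hölder continuous for $n\le4$ (Nečas and Šverák [NS]).

*Singularities.* Singular minimizers [SY, MS] are stationary singular solutions of (1.1), but they do not involve $\psi$. Blow-up is known for general quasilinear systems [SJ, Mo]. For $\partial_tD\psi(v)=\Delta v$, Trokhimtchouk [T] proved that bounded solutions are everywhere regular if $\psi$ is radial. I know of no earlier result deciding everywhere regularity for general $\psi$.

### New results

**Theorem 1 (non-uniqueness).** Let $m=n+3$ if $n\ge3$, and $m=n+2$ if $n\le2$. There are smooth admissible $\psi,F$ with the following properties on every smooth bounded domain $\Omega\subset\mathbb R^n$.

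(a) If $n\ge3$, there is $v^D\in C^\infty(\overline\Omega\times[-1,1])$ such that the problem with boundary datum $v^D$ and initial datum $v^D(\cdot,-1)$ has two distinct strong solutions. They coincide and are smooth on $\overline\Omega\times[-1,0)$.

(b) For every $n\ge1$ there is a bounded, compactly supported $v_0$, smooth except at one point, for which the problem with zero boundary datum has two distinct weak solutions. If $n\ge3$, then $v_0\in H^1_0$ and both solutions are strong.

Strong solutions satisfy both energy identities of [H1], so these identities do not select a solution.

**Theorem 2 (blow-up with linear diffusion).** Let $n\ge3$. There are a smooth admissible $\psi$ on $\mathbb R^{n+1}$ and a bounded strong solution of
$$\partial_tD\psi(v)=\Delta v\quad\text{in }\mathbb R^n\times\mathbb R$$
that is smooth except at $(0,0)$ and satisfies $v(x,0)=(0,x/|x|)$.

Equivalently, $w=D\psi(v)$ is a singular solution of $w_t=\Delta D\psi^*(w)$, a cross-diffusion system with a uniformly convex entropy. Thus the radial hypothesis in [T] cannot be dropped, and the continuity theorem of [NS] fails for (1.1) in dimensions 3 and 4.

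**Theorem 3 (regularity).** Let $\psi,F$ be admissible.

(a) There is $\delta=\delta(n,m,\lambda,\Lambda)>0$ such that, for every weak solution, $\Sigma(v)$ has parabolic Hausdorff dimension at most $n-\delta$.

(b) If $n\le2$ and $v$ is strong, then $\Sigma(v)=\emptyset$.

(c) If $n\le2$, $D^2\psi$ is Lipschitz and $v_0-v^D(t_0)\in H^1_0$, then the Cauchy–Dirichlet problem has exactly one weak solution, and it is strong.

So uniqueness and interior regularity hold for all smooth admissible systems with smooth data **if and only if $n\le2$**. I do not claim optimal values of $m$ or $\delta$. The degenerate Trudinger-type systems also proposed in [H1] are not treated here.

*Sources of the methods.* As in [SY, MS], we choose the singular map first and construct the convex function afterwards. Non-uniqueness through forward self-similar solutions appears for other equations in [JS, GGM]. The relative entropy method is due to Dafermos and DiPerna. Theorem 3 uses ideas from [H1, DM, NS], and a comparison over families of cylinders in the spirit of [KM].

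## 2. Tools

Write $b=D\psi$.

**Existence.** If $v_0-v^D(t_0)\in H^1_0$, there is a strong solution with
$$\sup_t\|v(t)\|_{H^1}+\|v_t\|_{L^2}\le C(1+\|v_0\|_{H^1}).\tag{2.1}$$
Here $C$ depends on $\psi,F,\Omega,v^D$ and an upper bound for $t_1-t_0$. This is the standard result obtained by testing the implicit Euler scheme with the increments of $v-v^D$; see [AL, §2] and, for $v^D=0$, [H1, Appendix].

**Relative entropy.** Set
$$H(v|u)=\psi^*(b(v))-b(v)\cdot u+\psi(u),$$
so that $\frac\lambda2|v-u|^2\le H(v|u)\le\frac\Lambda2|v-u|^2$. Suppose $v,u\in L^2H^1$, $u_t\in L^2$, and $\partial_tb(v)=\operatorname{div}\sigma$ with $\sigma\in L^2$. Then $b(v)\in L^2H^1$, and mollifying $b(v)$ justifies the distributional identity
$$\partial_tH(v|u)=(v-u)\cdot\operatorname{div}\sigma-(b(v)-b(u))\cdot u_t.\tag{2.2}$$

Let $Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$. The letter $\ell$ always denotes an affine map of $x$. For a weak solution, (2.2) with $u=\ell$ and $\sigma=DF(Dv)-DF(D\ell)$ gives
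$$\sup_t\int_{B_r}|v-\ell|^2+\iint_{Q_r}|Dv-D\ell|^2\le\frac C{(R-r)^2}\iint_{Q_R}|v-\ell|^2,\qquad r<R.\tag{2.3}$$

Now let $D^2\psi$ be Lipschitz, let $v$ be a weak solution with $v-u\in L^2H^1_0(\Omega)$, and let $e=\partial_tb(u)-\operatorname{div}DF(Du)\in L^2$. The right side of (2.2) equals
$$(v-u)\cdot\operatorname{div}[DF(Dv)-DF(Du)]-e\cdot(v-u)-u_t\cdot[b(v)-b(u)-D^2\psi(u)(v-u)].$$
Integrate over $\Omega$, removing boundary cutoffs by Hardy's inequality. Then $Y(t)=\int_\Omega H(v|u)$ satisfies
$$Y'+\lambda\|D(v-u)\|_2^2\le C\int_\Omega|u_t||v-u|^2+\int_\Omega|e||v-u|.\tag{2.4}$$

**Lemma 4.** A sequence of weak solutions bounded in $L^2H^1$ has a subsequence converging locally in $L^2H^1$ to a weak solution.

*Proof.* Apply the Aubin–Lions lemma to $b(v_k)$. Along a subsequence, $v_k\to v$ in $L^2_{\rm loc}$ and $DF(Dv_k)\rightharpoonup\sigma$, so $\partial_tb(v)=\operatorname{div}\sigma$. Identity (2.2) with $u=0$, applied to $v_k$ and to $v$, gives
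$$\iint\eta\,DF(Dv_k):Dv_k\to\iint\eta\,\sigma:Dv$$
for every test function $\eta$. Strong monotonicity of $DF$ now gives $Dv_k\to Dv$ in $L^2_{\rm loc}$. ∎

The next lemma is of a known type [Gh, Y].

**Lemma 5 (convex extension).**

(a) Let $\phi$ be smooth near a compact set $\mathcal K\subset\mathbb R^m$. Suppose $D^2\phi>0$ on $\mathcal K$, and $\phi(a')>\phi(a)+D\phi(a)\cdot(a'-a)$ for distinct $a,a'\in\mathcal K$. Then $\phi$ agrees near $\mathcal K$ with a smooth admissible function.

(b) Let $S$ be a closed manifold, and let $V,W:S\to\mathbb R^m$ and $\Psi:S\to\mathbb R$ be smooth. Suppose $d\Psi=W\cdot dV$, the quadratic form $dV\cdot dW$ is positive definite, and
$$\Psi(X')-\Psi(X)-W(X)\cdot(V(X')-V(X))>0\quad\text{for }X\ne X'.\tag{2.5}$$
Then $V$ is an embedding, and $W=D\psi\circ V$ for some smooth admissible $\psi$.

*Proof.* (a) There are $\varepsilon>0$ and a compact neighbourhood $\mathcal K'$ of $\mathcal K$ on which $\phi-\varepsilon|a|^2$ lies above all its tangent planes at points of $\mathcal K'$. For nearby pairs of points this follows from the Hessian condition, and for the others from compactness.

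The supremum $\Phi$ of these planes is convex and Lipschitz, and equals $\phi-\varepsilon|a|^2$ on $\mathcal K'$. Let $\Phi_\delta$ be its mollification. Take $\chi\in C_c^\infty(\operatorname{int}\mathcal K')$ equal to 1 near $\mathcal K$, and put
$$\psi=\Phi_\delta+\chi(\Phi-\Phi_\delta)+\varepsilon|a|^2.$$
The middle term tends to zero in $C^2$, so this works for small $\delta$.

(b) The map $V$ is an immersion because $dV\cdot dW>0$, and it is injective by (2.5). Identify $S$ with $V(S)$, let $\pi$ be the nearest-point projection, and set
$$\phi(a)=\Psi(\pi a)+W(\pi a)\cdot(a-\pi a)+A|a-\pi a|^2.$$
On $S$ we have $D\phi=W$, and $D^2\phi$ restricts to $dV\cdot dW$ on tangent vectors. The last term contributes $2A$ times the normal projection to the Hessian. Hence $D^2\phi>0$ on $S$ for large $A$, and (a) applies. ∎

## 3. Proof of Theorem 2

Put $\tau=t/|x|^2$ and $\omega=x/|x|$. We look for
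$$v=(f_0(\tau),f_1(\tau)\omega),\qquad w=(g_0(\tau),g_1(\tau)\omega)$$
that satisfy $w_t=\Delta v$ and the hypotheses of Lemma 5(b). The equation is equivalent to
$$g_0'=\mathcal Lf_0,\qquad g_1'=\mathcal Lf_1-(n-1)f_1,\qquad\text{where }\ \mathcal Lf=4\tau^2f''+(8-2n)\tau f'.\tag{3.1}$$

The pair $(f_1,g_1)$ will carry the singularity, but it may violate convexity on a compact interval of negative $\tau$. A large pair $(f_0,g_0)$ repairs this. It is then continued harmonically, and switched off just before $\tau=0$.

### Step 1. A positive pair

Define
$$k(\rho)=\frac{\sqrt{17(1+4\rho^2)}-5}{4\sqrt3}\quad(0\le\rho\le2),\qquad k(\rho)=\sqrt{\rho^2-1}\quad(\rho\ge2).$$
The two pieces match in $C^1$, and each satisfies
$$\rho k'-k>0,\qquad k''+(n+1)k'/\rho>0.$$
For the first piece this follows from $k''>0$, $k'(0)=0$ and $k(0)<0$. For the second it is a direct computation. The inequalities are strict and affine in $k''$, so we can mollify $k$ near $\rho=2$ and keep them.

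Set $\phi=2x\sqrt{-t}\,k(\rho)$ for $t<0$, where $\rho=|x|/\sqrt{-t}$. Set $\phi=2x\sqrt{|x|^2+t}$ for $\tau\ge-1/5$. These formulas agree where both apply, and define a smooth map away from the origin.

Write $\phi_t=\bar f(\tau)\omega$ and $\Delta\phi=\bar g(\tau)\omega$. This pair solves the second equation in (3.1). Explicitly,
$$\bar f=\rho(\rho k'-k),\qquad \bar g=2\rho k''+2(n+1)k'\qquad(\tau<0),$$
$$\bar f=(1+\tau)^{-1/2},\qquad \bar g=2(n+2)\bar f-2\bar f^{\,3}\qquad(\tau\ge-1/5).\tag{3.2}$$

Both functions are positive and tend to zero at $\pm\infty$. Their derivatives are negative on $[-1/5,\infty)$, and positive on $(-\infty,-R]$ for some $R>1$. At the points $(0,\pm1)$, the spatial derivatives of $\bar f\omega$ and $\bar g\omega$ are positive multiples of the identity.

We will use the three overlapping intervals
$$I_-=(-\infty,-R],\qquad I_0=[-R-1,-1/10],\qquad I_+=[-1/5,\infty).$$

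### Step 2. Steepening near $\tau=0$

Let $K$ be large and $\varepsilon=K^{-5}$. The constants $c,C>0$ below do not depend on $K$.

Take an even cutoff $0\le\zeta\le1$, supported in $(-1/5,1/5)$ and equal to 1 near zero. Put
$$u(\tau)=-\mu\,\zeta(\tau)\arctan(\tau/\varepsilon),$$
$$f_1=\bar f+u,\qquad g_1=\bar g+\int_{-\infty}^\tau(\mathcal Lu-(n-1)u).$$
The integrand is odd, so both corrections are supported in $(-1/5,1/5)$. Moreover,
$$|u|+|\tau u'|+|\tau^2u''|\le C\mu,\qquad u'\le C\mu,\qquad u'\le-\frac\mu{2\varepsilon}\ \text{ on }[-\varepsilon,0].$$
We can therefore fix a small $\mu>0$, independent of $K$, such that:

- $f_1,g_1>0$ on $\mathbb R$, and $f_1',g_1'<0$ on $I_+$;
- $f_1',g_1'\le-c$ on $[-1/5,0]$, and $f_1'\le-c/\varepsilon$ on $[-\varepsilon,0]$;
- $|f_1'|+|g_1'|\le C$ on $I_0$, and $\int_{\mathbb R}(|f_1'|+|g_1'|)\le C$.

### Step 3. The scalar component

Let $P_0$ be smooth, equal to 0 on $(-\infty,-R-2]$ and to 1 on $[-1/20,\infty)$, with $P_0'>0$ in between. Let $\chi$ be smooth and nonincreasing, equal to 1 on $(-\infty,-2]$ and to 0 on $[-1,\infty)$. Define
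$$P(\tau)=KP_0(\tau)\chi(\tau/\varepsilon^2),\qquad f_0'=|\tau|^{n/2-2}P,\qquad g_0'=4|\tau|^{n/2}P',$$
with $f_0(0)=g_0(0)=0$. Then $g_0'=\mathcal Lf_0$, and both functions are constant near $\pm\infty$.

We have $f_0'\ge0$ everywhere. Also $g_0'\ge0$ except on $[-2\varepsilon^2,-\varepsilon^2]$, where $|g_0'|\le CK\varepsilon^{n-2}\le CK\varepsilon$.

Since $n\ge3$, we have $f_0'\le K|\tau|^{-1/2}$ on $[-1,0)$. In addition, $f_0'=0$ for $\tau\ge-\varepsilon^2$. Considering $\tau\le-\varepsilon$ and $\tau\ge-\varepsilon$ separately, we obtain
$$\int_{\mathbb R}f_0'\le CK,\qquad f_0'\le CK\varepsilon^{-1/2}|f_1'|\quad\text{on }I_+.\tag{3.3}$$

Consider the kernel
$$\mathcal N(\alpha,\beta)=f_0'(\alpha)g_0'(\beta)+f_1'(\alpha)g_1'(\beta).$$
For large $K$ it has the following properties.

1. $\mathcal N>0$ on $I_-\times I_-$, by the signs of the four factors.
2. $\mathcal N\ge cK^2-C>0$ on $I_0\times I_0$.
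3. $\mathcal N>0$ on $I_+\times I_+$. This is clear if $g_0'(\beta)\ge0$. Otherwise (3.3) gives $\mathcal N\ge|f_1'(\alpha)|(c-CK^2\varepsilon^{1/2})>0$.
4. The negative part of $\mathcal N$ has integral over $\mathbb R^2$ at most $C+CK^2\varepsilon^3\le C$.

We claim that, for distinct $\tau,\tau'\in[-\infty,\infty]$,
$$\mathcal B(\tau,\tau'):=\int_\tau^{\tau'}\!\int_\tau^\alpha\mathcal N(\alpha,\beta)\,d\beta\,d\alpha>0.\tag{3.4}$$
Let $I$ be the open interval between $\tau$ and $\tau'$. Then $\mathcal B$ is the integral of $\mathcal N$ over the part of $I\times I$ on one side of the diagonal. If $I$ lies in one of $I_-,I_0,I_+$, the claim follows from properties 1–3. Otherwise $I\cap I_0$ has length at least $1/10$, and properties 2 and 4 give
$$\mathcal B\ge(cK^2-C)/200-C>0$$
for large $K$. Fix such a $K$.

### Step 4. Construction of $\psi$

The maps $v,w$ are smooth away from the origin and invariant under parabolic dilations. Restrict them to $S=\{|x|^4+t^2=1\}$, and put
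$$\Psi=\int_0^\tau(g_0f_0'+g_1f_1').$$
This function is continuous on $S$, and $d\Psi=w\cdot dv$ away from the poles $(0,\pm1)$. Since $w\cdot dv$ is smooth on $S$, so is $\Psi$.

Away from the poles,
$$dv\cdot dw=\mathcal N(\tau,\tau)\,d\tau^2+f_1g_1|d\omega|^2>0.$$
At the poles, positivity was noted in Step 1. The left side of (2.5) equals
$$\mathcal B(\tau,\tau')+g_1(\tau)f_1(\tau')(1-\omega\cdot\omega'),$$
which is positive for distinct points of $S$. Lemma 5(b) gives a smooth admissible $\psi$ with $w=D\psi(v)$. It also shows that **$v|_S$ is an embedding**.

With $d=|x|+|t|^{1/2}$, scaling gives
$$|v|\le C,\qquad|Dv|\le C/d,\qquad|v_t|\le C/d^2.\tag{3.5}$$
Cutting off a test function in $Q_r(0)$ produces errors $O(r^n)$, so the equation holds across the origin. Since $n\ge3$, (3.5) also shows that $v$ is strong. Finally, $f_0(0)=0$ and $f_1(0)=1$. ∎

## 4. Two continuations

We now add two components that vanish for $t\le0$ and are created at the singular point.

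**Proposition 6.** Let $n\ge1$. There are a smooth, nowhere zero map $Z:[0,\infty)\to\mathbb R^2$ and smooth symmetric positive definite matrices $A(r)$ with the following properties.

(i) Both are constant on $[0,1/3]$, and $A=I$ on $[2,\infty)$. The map $Z$ and all its derivatives decay faster than any power of $r$.

(ii) For every $\varepsilon>0$ there is an even, smooth admissible $F_1$ on $\mathbb R^{2\times n}$ such that $z=\varepsilon Z(|x|/\sqrt t)$ solves
$$\partial_t\big(A(|x|/\sqrt t)\,z\big)=\operatorname{div}DF_1(Dz)\quad\text{in }\mathbb R^n\times(0,1].$$

*Proof.* **Step 1. A homogeneous integrand.** Let $p\ge4$ be an even integer. For a matrix $N$ with rows $N^1,N^2$, put
$$G(N)=\frac{1-1/p}2\big(|N^1|^p+|N^2|^p\big)^{2/p}+\frac1{2p}|N|^2.$$
This function is 2-homogeneous and smooth away from zero, with $D^2G\ge I/p$. For unit vectors $\omega$ we have $DG(\zeta\otimes\omega)=J(\zeta)\otimes\omega$, where
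$$J(\zeta)^i=\Big(1-\frac1p\Big)\Big(\frac{|\zeta^i|}{|\zeta|_{\ell^p}}\Big)^{p-2}\zeta^i+\frac1p\zeta^i.$$
The map $J$ is odd, 1-homogeneous and strongly monotone. It is a diffeomorphism of $\mathbb R^2\setminus\{0\}$ and is the identity on $\mathbb Re_1$. If $\zeta^i$ is the coordinate of strictly larger modulus, then $J(\zeta)\to\zeta^ie_i$ as $p\to\infty$.

Let $Z_0=(1,0)$, take $Z_1,\dots,Z_4$ from the table, and set $\xi_j=J(Z_j-Z_{j-1})$.

| $j$ | $Z_j$ | $Z_j-Z_{j-1}$ | $\lim_{p\to\infty}\xi_j$ | $\lim_{p\to\infty}\xi_j\cdot Z_{j-1}$ |
|---|---|---|---|---|
| 1 | $(20,1)$ | $(19,1)$ | $(19,0)$ | 19 |
| 2 | $(-1,23)$ | $(-21,22)$ | $(0,22)$ | 22 |
| 3 | $(-26,-1)$ | $(-25,-24)$ | $(-25,0)$ | 25 |
| 4 | $(-13,-15)$ | $(13,-14)$ | $(0,-14)$ | 14 |

Also $(\sum_j\xi_j)\cdot Z_4\to(-6,8)\cdot(-13,-15)=-42$. Fix $p$ so large that
$$\xi_j\cdot Z_{j-1}>0\quad(1\le j\le4),\qquad\Big(\sum_j\xi_j\Big)\cdot Z_4<0,\tag{4.1}$$
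and no two consecutive vectors in the list $e_1,\xi_1,\dots,\xi_4,e_1$ point in opposite directions.

**Step 2. The profile.** Given a rapidly decaying $\xi:[0,\infty)\to\mathbb R^2$ that vanishes near zero, define
$$Z(r)=\int_r^\infty J^{-1}(\xi(s))\,ds,\qquad U(r)=\frac2r\xi(r)-2n\int_r^\infty\frac{\xi(s)}{s^2}\,ds.\tag{4.2}$$
Then $J(Z')=-\xi$ and $\frac r2U'=\xi'+\frac{n-1}r\xi$. Viewed as functions of $r=|x|/\sqrt t$, they therefore satisfy
$$\partial_tU=\operatorname{div}DG(DZ).\tag{4.3}$$
We will choose $\xi$ so that $U\cdot Z>0$ everywhere.

Let $\varphi(r)=cr^{1-n}e^{-r^2/4}$, normalized by $\int_1^\infty\varphi=1$. For small $\delta>0$, first take
$$\xi(r)=\begin{cases}\varphi(r)e_1,&r>1,\\ \xi_j/\delta,&1-j\delta<r<1-(j-1)\delta,\quad1\le j\le4,\\ \delta e_1,&1/2<r<1-4\delta,\\0,&r<1/2.\end{cases}$$

For $r>1$, the identity $\varphi'+\frac{n-1}r\varphi=-\frac r2\varphi$ gives $U=Z\ne0$.

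In the $j$-th thin layer, $Z$ runs along the segment from $Z_{j-1}$ to $Z_j$ as $r$ decreases. Hence $\xi_j\cdot Z\ge\xi_j\cdot Z_{j-1}>0$. The integral term in $U$ is bounded uniformly in $\delta$, so $U\cdot Z\ge c/\delta-C$.

For $r<1-4\delta$, with $\kappa=\int_1^\infty\varphi(s)s^{-2}ds>0$, we have
$$U\cdot Z=-2n\Big(\kappa e_1+\sum_j\xi_j\Big)\cdot Z_4+O(\delta).$$
The main term is positive by (4.1) and $e_1\cdot Z_4<0$.

Fix $\delta<1/20$ so small that $U\cdot Z>0$ everywhere, including both one-sided limits at each jump.

Now replace each jump of $\xi$ by a smooth convex interpolation of the two adjacent formulas over a very short interval. The integrals in (4.2) change uniformly little. With these integrals fixed, $U\cdot Z$ is affine in $\xi(r)$. Hence positivity persists.

The smoothed $\xi$ is nonzero on $[2/3,2]$ and lies in $\mathbb Re_1$ outside $[3/4,3/2]$. Thus $Z$ and $U$ are smooth. They are constant on $[0,1/3]$ and equal to each other on $[2,\infty)$. The matrix
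$$A=I-\frac{Z\otimes Z}{|Z|^2}+\frac{U\otimes U}{U\cdot Z}$$
is positive definite and satisfies $AZ=U$. This proves (i).

**Step 3. Smoothing the integrand.** Let $\nu=\varepsilon\min_{[2/3,2]}|Z'|>0$. Choose a smooth $0\le\chi\le1$ that vanishes near zero, equals 1 on $[\nu,\infty)$, and has $|s\chi'|+|s^2\chi''|$ uniformly small. A slowly varying function of $\log s$ will do. Then
$$F_1(N)=\tfrac12|N|^2+\chi(|N|)\big(G(N)-\tfrac12|N|^2\big)$$
is smooth admissible, since its Hessian is uniformly close to $(1-\chi)I+\chi D^2G$.

We have $DF_1=DG$ where $|N|\ge\nu$. The same holds where $N^2=0$, because $G-\frac12|N|^2$ and its gradient vanish there. For $0<t\le1$, the matrix $Dz$ always lies in one of these two sets. So (ii) follows from (4.3) and homogeneity. ∎

### Making the system autonomous

We use a self-similar base solution of $\partial_tD\psi_0(v)=\Delta v$:

- If $n\ge3$, take the solution of Theorem 2.
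- If $n=2$, take $v=x/\sqrt{|x|^2+t}$ for $t\ge0$. Let $\psi_0(a)=4|a|^2-\frac12|a|^4$ near $\{|a|\le1\}$, extended by Lemma 5(a). The computation (3.2) shows that the equation holds.
- If $n=1$, take $v=\operatorname{erf}(x/(2\sqrt t))$ for $t\ge0$, and $\psi_0(a)=a^2/2$.

In each case (3.5) holds. Put $r=|x|/\sqrt t$ for $t>0$. For $t\le0$, put $r=\infty$ and $z=0$. Then $z$ is smooth away from the origin.

Choose a smooth nondecreasing $\vartheta$ that is constant near $0$ and near $\infty$, with $\vartheta(r)=r$ on $[1/3,2]$. There is a smooth function $\varrho$ on the target space, constant outside a compact set, such that
$$\varrho(v(x,t))=\vartheta(r).$$
For $n\ge3$ this holds because $v|_S$ is an embedding. For $n\le2$ it holds because $|v|$ is a function of $r$ with positive derivative.

Extend $A$ and $Z$ as constants to negative arguments, and let $\Theta'=\frac12A'Z\cdot Z$. Apply Lemma 5(a) to the function
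$$(a,y)\mapsto\psi_0(a)+\tfrac12A(\varrho(a))y\cdot y$$
and the set $\mathcal K=\overline{\operatorname{range}v}\times\{0\}$. Its hypotheses hold because $\psi_0$ is uniformly convex and $A>0$. Call the extension $\psi_1$, and define
$$\psi(a,y)=\psi_1(a,y)-\varepsilon^2\Theta(\varrho(a)),\qquad F(M,N)=\tfrac12|M|^2+F_1(N).$$
Fix $\varepsilon$ so small that $\psi$ is smooth admissible and the maps
$$u^\pm=(v,\pm z)$$
take values in the neighbourhood where $\psi_1$ is given by the explicit formula. Take $F_1$ from Proposition 6 for this $\varepsilon$.

Along $u^\pm$ we have
$$D_a\psi-D\psi_0=\big(\tfrac12A'(\varrho)z\cdot z-\varepsilon^2\Theta'(\varrho)\big)D\varrho=0.$$
Indeed, the two terms cancel for $r\in[1/3,2]$, and both vanish otherwise. Therefore
$$D\psi(u^\pm)=(D\psi_0(v),\pm A(r)z).$$
Since $F_1$ is even, **both $u^+$ and $u^-$ solve (1.1)** up to time 1. They are smooth away from the origin, satisfy (3.5), and agree for $t\le0$.

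## 5. Proof of Theorems 1 and 3(c)

The boundary values of $u^+$ and $u^-$ on a bounded domain differ by a Gaussian tail. The next lemma removes this discrepancy. Call a quantity *flat* if it is $O(t^k)$ as $t\downarrow0$ for every $k$.

**Lemma 7.** Let $\psi,F$ be smooth admissible. Let $u\in L^2(0,1;H^1)\cap C([0,1];L^2)$ be smooth on $\overline\Omega\times(0,1]$, with boundary values $v^D$ and with $|u_t|\le C/t$. Suppose that the residual $e=\partial_tb(u)-\operatorname{div}DF(Du)$ is flat in $L^2(\Omega)$.

Then there is a weak solution $\tilde v$ with boundary datum $v^D$ such that $\|\tilde v(t)-u(t)\|_2$ is flat. It is strong if $\sup_t\|u(t)\|_{H^1}<\infty$.

*Proof.* Let $v_j$ be a strong solution on $[1/j,1]$ that starts from $u(1/j)$ and satisfies (2.1). By (2.4), $Y_j=\int_\Omega H(v_j|u)$ satisfies
$$Y_j'+\lambda\|D(v_j-u)\|_2^2\le\frac{C_0}tY_j+\|e\|_2^2,\qquad Y_j(1/j)=0.$$
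Hence
$$Y_j(t)\le\int_0^t(t/s)^{C_0}\|e(s)\|_2^2\,ds.$$
The right side is flat and independent of $j$.

Extend $v_j$ by $u$ for $t<1/j$. The differential inequality then bounds $v_j-u$ in $L^2(0,1;H^1_0)$. Lemma 4 gives a limit $\tilde v$ that solves (1.1) for $t>0$ and obeys the same bounds. It is continuous in $L^2$, because $b(\tilde v)-b(v^D)\in L^2H^1_0\cap H^1H^{-1}$. The last assertion follows from (2.1). ∎

*Proof of Theorem 1.* Translate so that $0\in\Omega$. Take $\eta\in C_c^\infty(\Omega)$ equal to 1 near zero.

(a) Put $\hat u^\pm=(v,\pm\eta z)$ and $v^D=(1-\zeta)(v,0)$, where $\zeta\in C_c^\infty(\Omega\times(-1,1))$ equals 1 near the origin. The residuals of $\hat u^\pm$ vanish near $x=0$. They are flat elsewhere, since $z$ and all its derivatives are flat there.

By (3.5), Lemma 7 applies and gives strong solutions $\tilde v^\pm$ on $[0,1]$. Both start from $(v(\cdot,0),0)$. Extend both by $(v,0)$ on $[-1,0]$.

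On a fixed ball about zero, $\hat u^+-\hat u^-=(0,2z)$. Thus
$$\|\hat u^+(t)-\hat u^-(t)\|_2\ge ct^{n/4}\quad\text{for small }t>0.\tag{5.1}$$
This is not flat, so $\tilde v^+\ne\tilde v^-$.

(b) Let $v_0=\eta\,(v(\cdot,0),0)$. Repeated differentiation of
$$u_t=(D^2\psi(u))^{-1}\operatorname{div}DF(Du)$$
determines formal time derivatives $a_k(x)$ at $t=0$, locally in terms of $a_0=v_0$, for $x\ne0$. They agree with $\partial_t^ku^\pm(\cdot,0)$ near zero, and vanish outside $\operatorname{supp}\eta$.

The functions $a_k-\partial_t^k(\eta u^\pm)(\cdot,0)$ are therefore smooth and supported in one compact subset of $\Omega\setminus\{0\}$. By Borel's lemma, they are the time derivatives at $t=0$ of smooth maps $\beta^\pm$ with spatial support in that set.

The maps $\hat u^\pm=\eta u^\pm+\beta^\pm$ have initial datum $v_0$, zero boundary values and flat residuals. They satisfy (3.5) and (5.1). Lemma 7 gives two distinct solutions, which are strong if $n\ge3$. ∎

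*Proof of Theorem 3(c).* Let $u$ be a strong solution and $v$ any weak solution with the same data. For $n\le2$, Ladyzhenskaya's inequality gives
$$\int_\Omega|u_t||v-u|^2\le C\|u_t\|_2\|v-u\|_2\|D(v-u)\|_2.$$
So (2.4) implies $Y'\le C\|u_t\|_2^2\,Y$. Gronwall's lemma gives $Y=0$. ∎

## 6. Proof of Theorem 3(a) and (b)

For a cylinder centred at $X=(x,t)$, write
$$\|f\|_{s,r}=\Big(\frac1{|Q_r|}\iint_{Q_r(X)}|f|^s\Big)^{1/s},\qquad E_v(X,r)=\min_\ell\|v-\ell\|_{2,r}.$$
Let $\ell_{X,r}$ be the minimizer, and put $\mathcal Dv=|v_t|+|D^2v|$.

A *frozen system* is a system $Bh_t=\operatorname{div}DF_\infty(Dh)$, where $B$ is a constant symmetric matrix, $F_\infty\in C^{1,1}$, and both $B$ and $D^2F_\infty$ lie between $\lambda I$ and $\Lambda I$. This class is invariant under parabolic scaling, under multiplying $h$ by a positive constant, and under subtracting an affine map. Formulas (2.2) and (2.3) remain valid for it.

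We use two Poincaré inequalities:
$$\inf_\ell\|v-\ell\|_{s,r}\le Cr^2\|\mathcal Dv\|_{s,r},\qquad\inf_{a\in\mathbb R^m}\|v-a\|_{s,r}\le Cr\|Dv\|_{s,r}.\tag{6.1}$$
The first holds for any map with $\mathcal Dv\in L^s$. The second holds for weak solutions: apply the usual parabolic Poincaré inequality to $\partial_tb(v)=\operatorname{div}(DF(Dv)-DF(0))$, and use that $b$ is bi-Lipschitz.

By (2.3) and the parabolic Sobolev inequality, $\|v-\ell\|_{s,r}\le C\|v-\ell\|_{2,2r}$ for some $s>2$. This holds on all cylinders, so the standard self-improvement of reverse Hölder inequalities [Gi, Ch. 6] gives
$$\|v-\ell\|_{2,r}\le C\|v-\ell\|_{1,2r}.\tag{6.2}$$

**Lemma 8.** There is $q=q(n,m,\lambda,\Lambda)\in(2,3)$ with the following properties.

(a) Weak solutions have $Dv\in L^q_{\rm loc}$.

(b) Strong solutions of (1.1), and weak solutions of frozen systems, satisfy $\|\mathcal Dv\|_{q,r}\le Cr^{-2}E_v(X,2r)$.

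(c) If $n\le2$, solutions of frozen systems satisfy $E_h(X,\theta r)\le C\theta^{2-2/q}E_h(X,r)$ for $0<\theta<1$. For linear frozen systems this holds in every dimension, with exponent 2.

*Proof.* (a) Inequalities (2.3), (6.2) and (6.1), with constant $\ell$, give $\|Dv\|_{2,r}\le C\|Dv\|_{1,4r}$. Apply Gehring's lemma on parabolic cylinders [GS].

(b) For every matrix $M$,
$$\|\mathcal Dv\|_{2,r}\le Cr^{-1}\|Dv-M\|_{2,4r}.$$
For strong solutions, the bound on $v_t$ is proved in [H1, §4.2] by testing with $\eta^2v_t$. Elliptic difference quotients on time slices then bound $D^2v$. For frozen systems, spatial difference quotients bound $D^2v$, and the equation bounds $v_t$.

Together with (2.3) and (6.2), this gives
$$\|\mathcal Dv\|_{2,r}\le Cr^{-2}\inf_\ell\|v-\ell\|_{1,16r}\le C\|\mathcal Dv\|_{1,16r}.$$
Gehring's lemma and a covering argument prove (b).

(c) The linear case is classical. For $n\le2$ we follow [NS]. Normalize so that $r=1$, $\ell_{X,1}=0$ and $E_h(X,1)=1$.

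A time difference quotient $k$ of $h$ solves $Bk_t=\operatorname{div}\sigma$, where $\sigma:Dk\ge\lambda|Dk|^2$ and $|\sigma|\le\Lambda|Dk|$. Test with
$$\eta^2\min(T,Bk\cdot k)^{(q-2)/2}k.$$
For $q$ close to 2, the term from differentiating the weight is absorbed. Letting $T\to\infty$ and using (b), we bound $h_t$ in $L^\infty_tL^q_x(Q_{1/4})$.

Spatial difference quotients bound $Dh$ in $L^\infty_tL^2_x(Q_{1/4})$. On each time slice, $\partial_jh$ solves a uniformly elliptic system with right side $\partial_j(Bh_t)$. After decreasing $q$ if necessary, Meyers' estimate bounds $D^2h$ in $L^\infty_tL^q_x(Q_{1/8})$. Now (6.1) gives $E_h(X,\theta)\le C\theta^{2-n/q}$. ∎

**Lemma 9 (approximation).** Given $\psi,F$ and $L,\eta>0$, there is $\varepsilon>0$ with the following property. Let $v$ be a weak solution near $\overline{Q_r(X)}$ with $\|v-a\|_{2,r}\le\varepsilon$ for some $|a|\le L$. Then some solution $h$ of a frozen system in $Q_{r/2}(X)$ satisfies
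$$\|v-\ell_{X,r}-h\|_{2,r/2}\le\eta E_v(X,r).$$
If also $|D\ell_{X,r}|\le L$ and $E_v(X,r)\le\varepsilon r$, the frozen system can be taken linear.

*Proof.* Suppose one of the assertions fails along a sequence with $\varepsilon_k\to0$. Denote the excesses by $E_k$ and the minimizers by $\ell_k$, so that $0<E_k\le\varepsilon_k$.

Rescale the cylinders to $Q_1$, and denote the rescaled $v_k,\ell_k$ by $\tilde v_k,\tilde\ell_k$. Along a subsequence, $\tilde\ell_k$ converges uniformly to a constant $a$. Put
$$u_k=\frac{\tilde v_k-\tilde\ell_k}{E_k},\qquad w_k=\frac{b(\tilde v_k)-b(\tilde\ell_k)}{E_k}.$$
Then $\partial_tw_k=\operatorname{div}DF_k(Du_k)$, where
$$DF_k(M)=\frac{r_k}{E_k}\Big[DF\Big(D\ell_k+\frac{E_k}{r_k}M\Big)-DF(D\ell_k)\Big].$$
Along a subsequence, $DF_k\to DF_\infty$ locally uniformly. Under the additional hypotheses, $DF_\infty$ is linear because $D^2F$ is continuous.

By (2.3), $u_k$ is locally bounded in $L^2H^1\cap L^s$ for some $s>2$. Let $B=D^2\psi(a)$. Continuity of $D^2\psi$ and equi-integrability give
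$$w_k-Bu_k\to0\ \text{ in }L^2_{\rm loc},\qquad E_k^{-2}H(\tilde v_k|\tilde\ell_k)-\tfrac12Bu_k\cdot u_k\to0\ \text{ in }L^1_{\rm loc}.$$

The spatial mollifications of $w_k$ at a fixed scale $\rho$ are locally bounded in space-time $H^1$. They differ from $Bu_k$ by $O(\rho)+o(1)$ in $L^2_{\rm loc}$. Hence a subsequence of $u_k$ converges in $L^2_{\rm loc}$ to some $u$.

We may assume $DF_k(Du_k)\rightharpoonup\sigma$, so $Bu_t=\operatorname{div}\sigma$. Pass to the limit in the rescaled identity (2.2), and compare with (2.2) for the limit equation. As in Lemma 4, this gives $Du_k\to Du$ in $L^2_{\rm loc}$. Thus $u$ solves a frozen system. Scaling back $E_ku$ gives a contradiction. ∎

For $\eta\le1$ and $\theta\le1/2$, the lemma gives
$$E_h(X,r/2)\le CE_v(X,r),\qquad E_v(X,\theta r)\le E_h(X,\theta r)+C\theta^{-(n+2)/2}\eta E_v(X,r).\tag{6.3}$$
Equivalence of norms on affine maps gives
$$|\ell_{X,\theta r}(x)-\ell_{X,r}(x)|+r|D\ell_{X,\theta r}-D\ell_{X,r}|\le C_\theta E_v(X,r).\tag{6.4}$$
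By (2.3), (6.1) and Campanato's criterion, $X_0\notin\Sigma(v)$ whenever $E_v(X,r)\le Cr^{1+\alpha}$ for some $\alpha>0$, all $X$ near $X_0$ and all small $r$.

*Proof of Theorem 3(b).* By Lemma 8(b), $\mathcal Dv\in L^q_{\rm loc}$ with $q>2\ge(n+2)/2$. So $v$ is continuous by the parabolic Sobolev embedding. Lemma 9 therefore applies at all small scales, locally uniformly in $X$.

Fix $0<\alpha<1-2/q$. Choose $\theta$ small and then $\eta$ small. Lemma 8(c) and (6.3) give $E_v(X,\theta r)\le\theta^{1+\alpha}E_v(X,r)$. Iterating proves the claim. ∎

**Lemma 10.** Let $v$ be a weak solution. If $E_v(X_0,r_k)/r_k\to0$ for some $r_k\to0$, and the affine maps $\ell_{X_0,r_k}$ have bounded coefficients, then $X_0\notin\Sigma(v)$.

*Proof.* Choose $L$ such that the values at $x_0$ and the slopes of these maps have norm less than $L-1$. Use the linear cases of Lemmas 8(c) and 9 in (6.3). This gives $\theta$ such that
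$$E_v(X,\theta r)\le\theta^{3/2}E_v(X,r)$$
whenever $|\ell_{X,r}(x)|,|D\ell_{X,r}|\le L$ and both $r$ and $E_v(X,r)/r$ are small.

Take $k$ large. By continuity in $X$, these conditions hold at $r=r_k$, with $L-1$ in place of $L$, for all $X$ near $X_0$. By (6.4), the values and slopes change under iteration by at most $CE_v(X,r_k)/r_k<1$ in total. So the conditions persist, and $E_v(X,r)\le Cr^{3/2}$. ∎

*Proof of Theorem 3(a).* A weak solution is not known to have second derivatives. We use those of its frozen approximations instead. Fix a small $\gamma>0$.

**Step 1. Reduction to points of small oscillation.** Since $Dv\in L^q_{\rm loc}$, the standard density theorem gives $r\|Dv\|_{q,r}=O(r^\gamma)$ outside a set of dimension at most $n+2-q+\gamma q$.

By (6.1) and telescoping, the remaining points form a countable union of relatively compact sets $T$ of the following kind. For some $j$, every $X\in T$ has a vector $|a_X|\le j$ such that
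$$\|v-a_X\|_{2,r}\le jr^\gamma\quad\text{for }r\le1/j.$$
Fix one such $T$. For any $\eta$, Lemma 9 applies at all small scales, uniformly on $T$.

**Step 2. A packing estimate.** Use the parabolic metric, whose balls are the cylinders $Q_r$. Define
$$\Pi(r)=\sup\sum_ir^{n+2-2q}E_v(X_i,r)^q,$$
where the supremum runs over all $r$-separated subsets $\{X_i\}$ of $T$. It is finite for small $r$. We claim that, for $\theta\le1/8$,
$$\Pi(\theta r)\le C_1\Pi(r)\quad\text{for }r\le r_0(\theta),\tag{6.5}$$
with $C_1$ independent of $\theta$.

Let $Y\in T$, and take $h$ from Lemma 9 on $Q_r(Y)$ with $\eta=\theta^{(n+6)/2}$. For $X\in Q_{r/8}(Y)$, the first inequality in (6.1) gives
$$(\theta r)^{n+2-2q}E_v(X,\theta r)^q\le C\iint_{Q_{\theta r}(X)}(\mathcal Dh)^q+C\theta^{n+2}r^{n+2-2q}E_v(Y,r)^q.$$
Sum over a $\theta r$-separated set of such points $X$. There are at most $C\theta^{-n-2}$ of them, and their cylinders lie in $Q_{r/4}(Y)$ with bounded overlap. By Lemma 8(b) and (6.3), the sum is at most
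$$Cr^{n+2-2q}E_v(Y,r)^q.$$
Now let $Y$ range over a maximal $r/8$-separated subset of $T$. This set is a union of at most $C(n)$ sets that are $r$-separated. This proves (6.5).

**Step 3. Counting bad cylinders.** Choose $\theta$ with $C_1\le\theta^{-\gamma}$, and let $r_k=\theta^kr_0$. Then $\Pi(r_k)\le Cr_k^{-\gamma}$. Consequently
$$T_k=\{X\in T:E_v(X,r_k)>r_k^{1+\gamma}\}$$
is covered by at most $Cr_k^{-s}$ cylinders of radius $r_k$, where $s=n+2-q+\gamma(q+1)$. The set of points lying in infinitely many $T_k$ therefore has dimension at most $s$.

At every other point $X$ of $T$, we have $E_v(X,r_k)\le r_k^{1+\gamma}$ for large $k$. By (6.4), the maps $\ell_{X,r_k}$ converge, so $X$ is regular by Lemma 10.

Letting $\gamma\downarrow0$, we conclude that $\Sigma(v)$ has dimension at most $n+2-q$. This proves the theorem with $\delta=q-2$. ∎
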